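\documentclass{amsart}
\usepackage{amsmath,amsthm,amssymb,mathrsfs}
\usepackage[T1]{fontenc}
\usepackage[colorlinks]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem*{thmx}{Main Theorem}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}
\numberwithin{equation}{section}

\newcommand{\sX}{\mathscr{X}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sY}{\mathscr{Y}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sF}{\mathscr{F}}
\newcommand{\sV}{\mathscr{V}}
\newcommand{\sO}{\mathscr{O}}
\newcommand{\sG}{\mathscr{G}}
\newcommand{\B}{\mathrm{B}}
\DeclareMathOperator{\Spec}{Spec}
\DeclareMathOperator{\rk}{rk}

\title{Proper good quotients for arbitrary groups and stacks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
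We classify the open substacks with a proper good moduli space in any integral algebraic stack of finite type with affine diagonal over an algebraically closed field of characteristic zero. They correspond bijectively to certain positive linear functionals on the $K$-theory of the stack. For a smooth proper variety with an action of a connected linear algebraic group, these functionals depend only on discrete data at the fixed points of a maximal torus. This extends the theory of sections and moment measures of Bia\l{}ynicki-Birula and Sommese from tori to all linear algebraic groups.
\end{abstract}

\maketitle

\section{Introduction}

Which open substacks of a given algebraic stack have a proper good moduli space? The valuative criteria of \cite{AHH} decide this for one open substack at a time. They do not say what kind of datum produces such substacks, in the way that a linearization does in geometric invariant theory.

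For $\mathbf{G}_m$ acting on a normal proper variety, the datum is a semi-section in the sense of Bia\l{}ynicki-Birula and Sommese; see \cite{BBS83}, and \cite{Z1} for an algebraic treatment over any field. For tori they conjectured that it is a moment measure \cite{BBS87}, and Heinloth and Zhang \cite{HZ} proved this for smooth projective varieties. For reductive groups, Zhang \cite{Z3} constructs proper quotients from those of a maximal torus. For general stacks he shows that there are finitely many solutions, and names their classification as the next problem \cite[\S1.2]{Z2}. He announces there an approach through the valuative criteria.

We solve this problem in characteristic zero by means of a linear invariant. Let $\sX$ be an integral stack, of finite type and with affine diagonal over an algebraically closed field $k$ of characteristic zero. For a $k$-point $x$, write $G_x$ for its stabilizer and $Z_x$ for its reduced closure. If $\sX=[X/G]$, then $Z_x$ is given by an orbit closure. Call a coherent sheaf \emph{small} if it is supported on finitely many flat limits of point closures (Definition \ref{def:small}).

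\begin{defn}\label{def:mm}
A \emph{moment measure} on $\sX$ is an integer-valued function $\mu$ on small sheaves, additive in short exact sequences, with the following properties.
\begin{itemize}
\item[(C)] \emph{Conservation.} $\mu$ is constant in flat one-parameter families, in the sense of Definition \ref{def:small}.
\item[(P)] \emph{Positivity.} $\mu(F)\ge0$ for all small $F$.
\item[(N)] \emph{Normalization.} For all $x$ in some dense open substack, $\mu(\sO_{Z_x})=1$, and $\mu(F)\le\dim F(x)^{G_x}$ for all torsion-free coherent sheaves $F$ on $Z_x$.
\item[(A)] \emph{Atomicity.} If $\mu(F)>0$, then $\mu(\sO_{Z_x})>0$ for some $x$ in the support of $F$.
\end{itemize}
\end{defn}

Here $F(x)$ is the fiber of $F$ at $x$. Every homomorphism from the Grothendieck group $G_0(\sX)$ of coherent sheaves to $\mathbf{Z}$ satisfies (C), by Lemma \ref{lem:cons}.

\begin{thmx}[Theorem \ref{thm:exist}, Proposition \ref{prop:surj}, Theorem \ref{thm:fixed}]
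There is a bijection
\[
\{\text{Moment measures on }\sX\}\longrightarrow
\begin{Bmatrix}\text{Non-empty open substacks of }\sX\\ \text{with a proper good moduli space}\end{Bmatrix}
\]
sending $\mu$ to $\sU_\mu=\{x:\mu(\sO_{Z_x})>0\}$. Its inverse sends $\sU$ to the Euler characteristic $\chi(\sU,-)$. In particular every moment measure extends to $G_0(\sX)$.

Suppose that $\sX=[X/G]$, where $X$ is a smooth proper variety and $G$ is a connected linear algebraic group with maximal torus $T$. Then $\mu(F)$ depends only on the numerical classes of the weight spaces of the derived restriction of $F$ to $X^T$.
\end{thmx}

Thus the numerical conditions force the semistable locus to be open, its closed points to have reductive stabilizers, and the moduli space to exist and be proper. We do not assume that $\sX$ is normal, a global quotient or locally reductive. Moduli spaces are algebraic spaces and need not be schemes.

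Three further results accompany the theorem.
\begin{enumerate}
\item Stability conditions can be superposed. An integral affine combination of indicator functions of polystable loci defines a proper moduli space as soon as it is non-negative (Corollary \ref{cor:super}).
\item For finite stabilizers there is a simpler classification by linear forms on zero-cycles (Theorem \ref{thm:DM}). For a smooth complex $G$-variety it is a problem in finite-dimensional linear algebra.
\item One-parameter subgroups cannot give such a classification. On a smooth projective $\mathrm{PGL}_2$-fourfold we exhibit a proper quotient that satisfies no Hilbert--Mumford criterion and is not induced by a proper torus quotient (Proposition \ref{prop:ex}).
\end{enumerate}

\begin{rmk}
In general Definition \ref{def:mm} involves infinitely many conditions, although it has finitely many solutions. For tori acting on smooth projective varieties, \cite{HZ} remains more precise: stability depends only on which fixed components an orbit closure meets, and this holds in every characteristic.
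\end{rmk}

The proof plays two inequalities against each other. Positivity bounds $\mu$ from below by the dimension of the invariants in a local quotient chart. Normalization bounds $\mu$ from above at general points. Along a degeneration of a general point, conservation and semicontinuity force the two bounds to agree. This makes the chart an open immersion on the degeneration (Proposition \ref{prop:limit}). A second comparison of the same kind shows that the charts of the whole stack satisfy the gluing criterion of \cite{AFS}.

Several ideas come from earlier work. Using degenerations of the general orbit as test objects is the approach of \cite{BBS83,Z1}. Heinloth and Zhang \cite{HZ} observed that an open substack of a smooth stack with a proper coarse space is determined by a linear form on cohomology. Conservation of number is used to prove properness in \cite[Proposition 4.7]{Z3}. What is new here is the passage to $K$-theory, which detects stabilizers, and the construction of the moduli space from the linear form.

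\section{Preliminaries}

Throughout, $k$ is algebraically closed of characteristic zero. Stacks are of finite type over $k$ with affine diagonal, points are $k$-points, and varieties are integral. A coherent sheaf on an integral stack is \emph{torsion-free} if it has no non-zero subsheaf with nowhere dense support.

We use two standard facts without comment. A set of points is constructible if, for every variety mapping to the stack, its preimage contains or misses a dense open subset. Valuative criteria can be tested on local rings of smooth curves, allowing finite covers of the curve for the existence part.

\subsection{Recollections on good moduli spaces}

Let $q\colon\sW\to W$ be a good moduli space. By \cite{Alp}, $q$ is surjective and universally closed, its formation commutes with base change, and each fiber has a unique closed point. The functor $q_*$ is exact and preserves coherence. The good moduli space of a closed substack is its scheme-theoretic image in $W$.

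\begin{thm}[{\cite[Theorems 1.1 and 1.2]{AHR}}]\label{thm:AHR}
Let $y$ be a point of a stack $\sX$ and $L\subseteq G_y$ a reductive subgroup. There are an affine $L$-scheme $\Spec A$ of finite type, a fixed point $w$, and a smooth affine morphism $f\colon[\Spec A/L]\to\sX$ with $f(w)=y$ and $f^{-1}(\B G_y)=\B L$. If $L=G_y$, then $f$ can be taken \'etale.
\end{thm}

We call $f$ a \emph{chart at $y$} when $L$ is a Levi subgroup of $G_y$. Levi subgroups exist because the characteristic is zero.

\begin{thm}[{\cite[Theorem 1.2]{AFS}}]\label{thm:AFS}
A stack has a good moduli space if the following two conditions hold.
\begin{enumerate}
\item Every closed point has a reductive stabilizer and an \'etale chart that sends closed points to closed points and preserves their stabilizers.
\item The closure of every point has a good moduli space.
\end{enumerate}
\end{thm}

Let $y$ be a point and $L$ a Levi subgroup of $G_y$. Pass to an open substack in which $y$ is closed, and let $I$ be the ideal of $\B G_y$ there. For a coherent sheaf $F$ put
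\[
e_y(F)=\sum_{n\ge0}\dim\,(I^nF/I^{n+1}F)^{L}\in\mathbf{Z}_{\geq 0}\cup\{\infty\}.
\]
If $f$ is a chart at $y$, then $e_y(F)=e_w(f^*F)$, because $f$ is flat and $f^{-1}(\B G_y)=\B L$.

\begin{lem}\label{lem:length}
Let $q\colon\sW\to W$ be a good moduli space, $w$ a closed point and $F$ a coherent sheaf. The length of $q_*F$ at $q(w)$ is $e_w(F)$.
\end{lem}
\begin{proof}
We may assume that $W$ is affine. Let $\mathfrak m$ be the ideal of $q(w)$, and put $M_n=H^0(I^nF)$. By exactness, $\dim M_0/M_n$ is the $n$-th partial sum of $e_w(F)$. This module is killed by $\mathfrak m^n$, so it is a quotient of $(M_0)_{\mathfrak m}$.

A section lying in every $M_n$ vanishes near $w$, by Krull's theorem on an atlas. Its support is closed and misses $w$, so it misses the whole fiber of $q$. Since $q$ is closed, the section is zero in $(M_0)_{\mathfrak m}$. The lemma follows.
\end{proof}

Applying this to a chart shows that $e_y$ is additive in short exact sequences.

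\subsection{Families of point closures}

The next lemma is a variant of \cite[Lemma 2.1]{Z2}.

\begin{lem}\label{lem:generic}
Let $S$ be an affine variety, $\gamma\colon S\to\sX$ a morphism, and $\sY\subseteq\sX\times S$ the scheme-theoretic image of its graph. Each of the following holds after shrinking $S$.
\begin{enumerate}
\item The group scheme $\sG=\mathrm{Aut}(\gamma)$ is flat, and $\sY^\circ=\B\sG$ is a dense open substack of $\sY$.
\item The stack $\sY$ is flat over $S$, with fibers $\sY_s=Z_{\gamma(s)}$.
\item A given coherent sheaf on $\sY$ is locally free on $\sY^\circ$. If it is torsion-free, so are its fibers over $S$.
\item For a given vector bundle $\sV$ on $\sY^\circ$ and every $s$,
\[
\dim_{k(S)}H^0(\sY^\circ,\sV)\otimes k(S)=\dim\sV_s^{G_{\gamma(s)}}.
\]
\end{enumerate}
In particular, the closed points of a stack form a constructible set.
\end{lem}
\begin{proof}
Once $\sG$ is flat, the graph factors through a dominant monomorphism $\B\sG\to\sY$ of integral stacks. By generic flatness this is an open immersion over a dense open substack. Open substacks of $\B\sG$ are pulled back from $S$. This gives (1) and the first part of (3).

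Let $\sF$ be torsion-free. On an affine atlas of $\sY$, choose a function $h$ that vanishes outside $\sY^\circ$ and lies in no minimal prime. It is a non-zero-divisor on $\sF$. After shrinking, $\sF/h\sF$ is flat over $S$, so $h$ is a non-zero-divisor on every $\sF_s$. Hence $\sF_s$ has no sections supported outside $\sY^\circ_s=\B G_{\gamma(s)}$. The case $\sF=\sO_\sY$, together with generic flatness, gives (2). The general case then gives (3).

For (4), view $\sV$ as a comodule $V$. Its sections form the kernel of the map $V\to V\otimes\sO(\sG)$ given by the coaction minus $v\mapsto v\otimes1$. After shrinking, both modules are free, and the map is given by a finite matrix of constant rank.

Finally, by (2), the point $\gamma(s)$ is closed exactly when $s$ is not in the image of $\sY-\sY^\circ$. That image is constructible.
\end{proof}

\begin{defn}\label{def:small}
A \emph{path} is a morphism $\gamma\colon C^\circ\to\sX$, where $C^\circ$ is a dense open subset of a smooth connected projective curve $C$. Let $\sY=\sY_\gamma\subseteq\sX\times C$ be the scheme-theoretic image of its graph. It is integral and flat over $C$. Its fibers $\sY_c\subseteq\sX$, for $c\in C(k)$, are called \emph{limits}.

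A coherent sheaf is \emph{small} if its support lies in a finite union of limits. A function $\mu$ on small sheaves satisfies (C) if $\mu(\sF_c)$ is independent of $c$, for every path $\gamma$ and every coherent sheaf $\sF$ on $\sY_\gamma$ that is flat over $C$.
\end{defn}

Constant paths show that every $Z_x$ is a limit. For a path we use the notation $\sY^\circ$ of Lemma \ref{lem:generic}, over a sufficiently small open subset of $C^\circ$.

\begin{lem}\label{lem:cons}
\begin{enumerate}
\item Every homomorphism $G_0(\sX)\to\mathbf{Z}$ satisfies $\mathrm{(C)}$.
\item The points of $\sX$ can be divided into finitely many constructible sets such that, for every $\mu$ satisfying $\mathrm{(C)}$, the function $x\mapsto\mu(\sO_{Z_x})$ is constant on each of them.
\end{enumerate}
\end{lem}
\begin{proof}
By flatness, $[\sF_c]$ is the pushforward of $[\sF]\cdot[\sO_c]$ along $\sX\times C\to\sX$. Hence $c\mapsto[\sF_c]$ induces a homomorphism $\mathrm{Pic}(C)\to G_0(\sX)$. The group $\mathrm{Pic}^0(C)$ is divisible, so it has no non-zero homomorphism to $\mathbf{Z}$. This proves (1).

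For (2), let $S$ be as in Lemma \ref{lem:generic}(2). Any two points of $S$ lie in the image of a smooth connected curve $C^\circ$. Let $\gamma$ be the resulting path. For $c\in C^\circ$, its limit $\sY_c$ contains $\gamma(c)$ and is contained in the corresponding fiber of the family over $S$. So $\sY_c=Z_{\gamma(c)}$, and the function is constant on $S$. Now use noetherian induction on an atlas.
\end{proof}

\section{Characterization for properness}

In this section $\sX$ is integral and $\mu$ is a moment measure on it. Our goal is the following theorem.

\begin{thm}\label{thm:exist}
The set $\sU_\mu$ is a non-empty open substack with a proper good moduli space. For every small sheaf $F$ on $\sX$ we have $\mu(F)=h^0(\sU_\mu,F)$.
\end{thm}

\subsection{Consequences of (P) and (A)}

\begin{lem}\label{lem:open}
The set $\sU=\sU_\mu$ is open and non-empty.
\end{lem}
\begin{proof}
It is non-empty by (N) and constructible by Lemma \ref{lem:cons}. If it were not open, there would be a path $\gamma$ and a point $o\in C^\circ$ such that $\gamma(o)\in\sU$, while $\gamma(c)\notin\sU$ for general $c$. But $\sO_{\sY_o}$ surjects onto $\sO_{Z_{\gamma(o)}}$. For general $c$, conditions (C) and (P) therefore give
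\[
\mu(\sO_{Z_{\gamma(c)}})=\mu(\sO_{\sY_o})\ge\mu(\sO_{Z_{\gamma(o)}})>0,
\]
a contradiction.
\end{proof}

By (P) and (A), $\mu$ vanishes on small sheaves supported outside $\sU$. Let $i\colon\sU\to\sX$ be the inclusion. A small sheaf $F$ on $\sU$ extends to a coherent subsheaf of $i_*F$, and this extension is small on $\sX$.

All small extensions of $F$ have the same measure. Indeed, any two of them map to the sum of their images in $i_*F$, with kernels and cokernels supported outside $\sU$. Exact sequences, torsion-free sheaves and flat families over curves extend in the same way.

So $\mu$ descends to a moment measure on $\sU$. \emph{For the rest of this section, all closures and limits are taken in $\sU$.}

\begin{lem}\label{lem:lower}
For every small sheaf $F$ on $\sU$ we have $\sum_ye_y(F)\le\mu(F)$, where $y$ runs over the closed points of $\sU$.
\end{lem}
\begin{proof}
Let $y$ be closed and let $V$ be a representation of $G_y$. The number of trivial composition factors of $V$ is $\dim V^L$. Each of them has measure at least $1$, because $y\in\sU$. So (P) gives $\mu(V)\ge\dim V^L$.

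For finitely many distinct closed points with ideals $I_1,\dots,I_r$, the map $F\to\bigoplus_j F/I_j^nF$ is surjective. Filter each summand by the powers of $I_j$, and let $n$ grow.
\end{proof}

\subsection{Consequence of (N)}

Call a point \emph{normalized} if it satisfies both conditions in (N).

\begin{prop}\label{prop:limit}
Let $\gamma$ be a path in $\sU$ all of whose points are normalized, and let $o\in C(k)$. Then $\sY_o$ has a unique closed point, the stabilizer of this point is reductive, and $\sY_o\to\Spec k$ is a good moduli space. Moreover $\mu(F)=h^0(F)$ for every coherent sheaf $F$ on $\sY_o$.
\end{prop}
\begin{proof}
\emph{Step 1: a chart over the curve.} By (C) we have $\mu(\sO_{\sY_o})=1$. So $\sY_o$ is non-empty, and by Lemma \ref{lem:lower} it has exactly one closed point $y$. Choose a chart
\[
f\colon\sW=[\Spec A/L]\to\sY
\]
at $(y,o)$, and let $\pi\colon\sW\to W=\Spec A^L$ be its good moduli space. The map $\sW\to C$ factors through $W$.

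For $\sF$ coherent on $\sY$, put $M(\sF)=H^0(\sW,f^*\sF)$. This is an exact functor to finite $A^L$-modules. If $\sF$ is flat over $C$, so is $M(\sF)$. By Lemmas \ref{lem:length} and \ref{lem:lower}, the fiber of $M(\sF)$ over $o$ has length at most $\mu(\sF_o)$ at $\pi(w)$.

Taking $\sF=\sO_\sY$, we find that $W\to C$ is \'etale at $\pi(w)$. Shrink $W$ to a smooth connected affine curve that is \'etale over $C$. Now replace $C$ by the smooth completion of $W$, the path by its pullback, and $f$ by $(f,\pi)\colon\sW\to\sY\times_CW$. Scheme-theoretic images commute with flat base change, so $\sY_o$ is unchanged, and the new $f$ is again a chart.

We may therefore assume that $W$ is an open neighbourhood of $o$ in $C$. For $\sF$ flat over $C$ and any $c$, we obtain
\begin{equation}\label{eq:rank}
\rk M(\sF)\le\mu(\sF_o)=\mu(\sF_c).
\end{equation}

\emph{Step 2: the chart has no new sections.} Put $K=k(C)$. Let $j\colon\sY^\circ\to\sY$ be the inclusion, taken over a small affine open subset of $W$, and let $\sV$ be a vector bundle on $\sY^\circ$. We claim that
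\begin{equation}\label{eq:sections}
H^0(\sY^\circ,\sV)\otimes K\longrightarrow H^0(f^{-1}\sY^\circ,f^*\sV)\otimes K
\end{equation}
is bijective. It is injective because $f$ is dominant and $\sY$ is integral.

Let $d$ be the dimension of the source. The sheaf $j_*\sV$ is the filtered union of its coherent subsheaves $\sF$ that restrict to $\sV$, and these are torsion-free. By flat base change, the target of \eqref{eq:sections} is the union of the spaces $M(\sF)\otimes K$. For each such $\sF$ and general $c$, the point $\gamma(c)$ is normalized, so \eqref{eq:rank} and Lemma \ref{lem:generic} give
\begin{equation}\label{eq:squeeze}
\rk M(\sF)\le\mu(\sF_c)\le\dim\sV_c^{G_{\gamma(c)}}=d.
\end{equation}
This proves the claim. It also shows that \eqref{eq:squeeze} consists of equalities when $\sF$ is large enough.

\emph{Step 3: the chart is an open immersion.} The algebra $\mathscr{A}=(f_*\sO_\sW)|_{\sY^\circ}$ is generated by a coherent subsheaf $\mathscr{E}$. After shrinking, $\mathscr{E}$ is locally free. Apply \eqref{eq:sections} to $\sV=\mathscr{E}^\vee$. It says that, after further shrinking, the inclusion $\mathscr{E}\to\mathscr{A}$ factors through $\sO_{\sY^\circ}$. Since $f$ is affine, it is an isomorphism over $\sY^\circ$.

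As $f$ is smooth, it is therefore \'etale. Its diagonal is an open and closed immersion. The complement of the diagonal is \'etale over $\sY$ and misses $\sY^\circ$, so it is empty. Hence $f$ is an open immersion.

The image of $f$ contains the only closed point of $\sY_o$, so it contains all of $\sY_o$. Thus $G_y=L$, and $\sY_o=\pi^{-1}(o)$ has good moduli space $\Spec k$.

\emph{Step 4: the measure is $h^0$.} For $\sF$ coherent on $\sY$, put $\delta(\sF)=\mu(\sF_c)-\rk M(\sF)$ with $c$ general. This function is additive. It is non-negative, by \eqref{eq:rank} applied to $\sF$ modulo its $\sO_C$-torsion.

By the end of Step 2, every torsion-free $\sF$ is contained in a coherent sheaf on which $\delta$ vanishes. So $\delta(\sF)=0$, and therefore
\[
\mu(\sF_o)=\rk M(\sF)=h^0(\sF_o).
\]

On coherent sheaves on $\sY_o$, the function $\mu-h^0$ is additive by Step 3. It is non-negative by Lemmas \ref{lem:length} and \ref{lem:lower}. Any such sheaf $F$ is a quotient of a vector bundle on $[\Spec A/L]$. Extending this bundle to a torsion-free sheaf $\sF$ on $\sY$ exhibits $F$ as a quotient of $\sF_o$. Hence $\mu(F)=h^0(F)$.
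\end{proof}

\begin{cor}\label{cor:all}
Every point of $\sU$ is normalized, so Proposition \ref{prop:limit} holds for every path in $\sU$. In particular, every $Z_x$ has a good moduli space and every closed point has a reductive stabilizer.
\end{cor}
\begin{proof}
Normalized points fill a dense open substack. A curve on an atlas therefore shows that any point $x$ lies in a limit $\sY_o$ of a path of normalized points. By the proposition, $\mu=h^0$ on coherent sheaves on $Z_x\subseteq\sY_o$, and $h^0(\sO_{Z_x})=1$. If $F$ is torsion-free on $Z_x$, then $H^0(F)$ injects into $F(x)^{G_x}$. So $x$ is normalized. The last assertion is the case of constant paths.
\end{proof}

\subsection{Construction of the moduli space}

\begin{prop}\label{prop:gms}
The stack $\sU$ has a good moduli space.
\end{prop}
\begin{proof}
Let $y$ be a closed point, $f\colon(\sW,w)\to(\sU,y)$ an \'etale chart, and $\pi\colon\sW\to W$ its good moduli space. Call a closed point $w'$ of $\sW$ \emph{bad} if $f(w')$ is not closed or $G_{w'}\ne G_{f(w')}$. By Theorem \ref{thm:AFS} and Corollary \ref{cor:all}, it suffices to show that some affine neighbourhood of $\pi(w)$ has no bad points above it.

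Bad points form a constructible set. For the closedness conditions this is Lemma \ref{lem:generic}. For the stabilizers it holds because the inertia stack of $\sW$ is open and closed in the pullback of the inertia stack of $\sU$.

Suppose that $\pi(w)$ lies in the closure of the image of the bad points. Then there are a path $\gamma'\colon C^\circ\to\sW$ consisting of bad points and a point $o\in C$ at which $\pi\gamma'$ extends with value $\pi(w)$. To find them, take a variety of bad points whose image has $\pi(w)$ in its closure, compactify it over $W$, and choose a curve through a point over $\pi(w)$.

Put $\gamma=f\gamma'$ and $\sY=\sY_\gamma$. Write $H_c\subseteq G_c$ for the stabilizers of $\gamma'(c)$ and $\gamma(c)$. We claim that for $\sF$ torsion-free on $\sY$ and $c$ general,
\begin{equation}\label{eq:H}
\dim\sF_c(\gamma(c))^{H_c}\le\mu(\sF_c).
\end{equation}

Consider the coherent sheaf $\mathscr{M}=(\pi\times\mathrm{id})_*(f\times\mathrm{id})^*\sF$ on $W\times C$. Its restriction to $W\times\{c\}$ is $\pi_*f^*\sF_c$. Since $\gamma'(c)$ is closed and $\pi_*$ is exact, the fiber of $\mathscr{M}$ at $(\pi\gamma'(c),c)$ surjects onto $\sF_c(\gamma(c))^{H_c}$. Its fiber at $(\pi(w),o)$ has dimension at most $e_y(\sF_o)\le\mu(\sF_o)=\mu(\sF_c)$. Semicontinuity of the fiber dimension gives \eqref{eq:H}.

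First apply \eqref{eq:H} to the ideal $\mathscr{J}$ of the reduced closed substack $\partial=\sY-\sY^\circ$. For general $c$ we get $\mu(\mathscr{J}_c)\ge1=\mu(\sO_{\sY_c})$, so $\mu(\sO_{\partial_c})=0$. By Lemma \ref{lem:lower}, $\partial_c$ is empty. Thus $\gamma(c)$ is closed.

Next, after shrinking $C^\circ$, the preimage of $\sY^\circ$ in $\sW\times C$ is finite \'etale over $\sY^\circ$. Let $\sF$ be a torsion-free extension to $\sY$ of the direct image of its structure sheaf. Then $\sF_c(\gamma(c))$ is the permutation representation on a finite $G_c$-set, one of whose orbits is $G_c/H_c$.

By \eqref{eq:H} and normalization, this set has no more $H_c$-orbits than $G_c$-orbits. So $H_c$ acts transitively on $G_c/H_c$, that is, $H_c=G_c$. Hence $\gamma'(c)$ is not bad for general $c$, a contradiction.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:exist}]
Let $q\colon\sU\to Y$ be the good moduli space. For a path $\gamma$ in $\sU$, the closure $\Gamma\subseteq Y\times C$ of the graph of $q\gamma$ is the good moduli space of $\sY_\gamma$. It is flat over $C$, and by Proposition \ref{prop:limit} its fiber over every point of $C$ is $\Spec k$. So $\Gamma\to C$ is an isomorphism. Hence $q\gamma$ extends uniquely over every point of $C$.

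Every path in $Y$ lifts to $\sU$ after a finite cover of the curve. So $Y$ is separated and proper.

A small sheaf on $\sU$ has a finite filtration whose quotients are coherent sheaves on limits, and its direct image in $Y$ has finite support. Thus $h^0$ is additive on small sheaves, and Proposition \ref{prop:limit} gives $\mu=h^0$.
\end{proof}

\section{Proof of Main Theorem}

Theorem \ref{thm:exist} shows that $\mu\mapsto\sU_\mu$ is well defined. We now prove that it is bijective. The assertion about fixed points is proved in \S\ref{sec:fixed}.

\subsection{Surjectivity}

\begin{prop}\label{prop:surj}
Let $\sU\subseteq\sX$ be a non-empty open substack with a proper good moduli space $q\colon\sU\to Y$. Then
\[
\mu_\sU(F)=\chi(\sU,F)=\chi(Y,q_*(F|_\sU))
\]
is a moment measure, and $\sU_{\mu_\sU}=\sU$. For small $F$,
\begin{equation}\label{eq:sum}
\mu_\sU(F)=h^0(\sU,F)=\sum_{y\text{ closed in }\sU}e_y(F).
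\end{equation}
\end{prop}
\begin{proof}
Since $q_*$ is exact and $Y$ is proper, $\mu_\sU$ is a homomorphism on $G_0(\sX)$. So it satisfies (C).

If a path misses $\sU$, so do its limits. If it meets $\sU$, the image of $\sY\cap(\sU\times C)$ in $Y\times C$ is an irreducible curve dominating $C$. Hence $q_*(F|_\sU)$ has finite support for small $F$. With Lemma \ref{lem:length} this gives \eqref{eq:sum}, and so (P).

For $x\in\sU$, the good moduli space of $Z_x\cap\sU$ is the reduced point $q(x)$, so $\mu_\sU(\sO_{Z_x})=1$. For $x\notin\sU$, the intersection is empty and the value is $0$. This proves $\sU_{\mu_\sU}=\sU$ and (A). Finally, if $x\in\sU$ and $F$ is torsion-free on $Z_x$, then $H^0(\sU,F)$ injects into $F(x)^{G_x}$. This gives (N).
\end{proof}

\subsection{Injectivity}

By Theorem \ref{thm:exist}, a moment measure $\mu$ equals $h^0(\sU_\mu,-)$. It is therefore determined by $\sU_\mu$. This completes the proof of the bijection.

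\subsection{Applications}

Together with Lemma \ref{lem:cons}(2), the bijection recovers in our setting the finiteness theorem of \cite{Z2}. It can also be stated in terms of point masses, as in \cite{BBS87}. Write $m_\sU$ for the indicator function of the set of closed points of $\sU$.

\begin{cor}\label{cor:mass}
Let $m$ be a function from the points of $\sX$ to $\mathbf{Z}_{\ge0}$. Then $m=m_\sU$ for a non-empty open substack $\sU$ with a proper good moduli space if and only if
\[
\mu(F)=\sum_{m(y)>0}m(y)\,e_y(F)
\]
is finite on small sheaves and satisfies $\mathrm{(C)}$ and $\mathrm{(N)}$.
\end{cor}
\begin{proof}
Necessity is Proposition \ref{prop:surj}. Conversely, $\mu$ is additive and non-negative. It satisfies (A) because $e_y(\sO_{Z_x})\ge1$ for $y\in Z_x$. So $\mu$ is a moment measure, and $m$ is supported in $\sU=\sU_\mu$.

For $x\in\sU$, the equality $\mu(\sO_{Z_x})=1$ shows that $m$ has total mass $1$ on $Z_x\cap\sU$. Applied to closed points, this shows that $m=1$ on them. Every $Z_x\cap\sU$ contains a closed point of $\sU$, so $m=0$ elsewhere.
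\end{proof}

\begin{cor}[Superposition]\label{cor:super}
Let $\sU_1,\dots,\sU_r$ be non-empty open substacks with proper good moduli spaces, and let $a_1,\dots,a_r$ be integers with $\sum a_i=1$. If $m=\sum a_im_{\sU_i}$ is non-negative, then $m=m_\sU$ for a unique open substack $\sU$, and $\sU$ has a proper good moduli space.
\end{cor}
\begin{proof}
By \eqref{eq:sum}, the function attached to $m$ is $\mu=\sum a_i\mu_{\sU_i}$. It is finite and satisfies (C).

Let $x\in\bigcap_i\sU_i$. Each $m_{\sU_i}$ has total mass $1$ on $Z_x$, and hence so does $m$. Being non-negative, $m$ is concentrated on $Z_x$ at a single point, which is closed in some $\sU_i$. For this $i$ we have $\mu=\mu_{\sU_i}$ on sheaves on $Z_x$. This proves (N), so Corollary \ref{cor:mass} applies. An open substack is determined by its closed points, which gives uniqueness.
\end{proof}

So the solutions are exactly the non-negative lattice points in their own affine span. The combinatorial precedent for this is the polytope of all triangulations of a point configuration \cite{DHSS}.

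\section{Group actions}

\subsection{Reduction to fixed points}\label{sec:fixed}

For a smooth proper variety $S$, a class $\beta\in K_0(S)$ is \emph{numerically trivial} if $\chi(S,\beta\beta')=0$ for all $\beta'$. The quotient $K_{\mathrm{num}}(S)$ by these classes is a lattice of finite rank.

Let a connected linear algebraic group $G$ with maximal torus $T$ act on a smooth proper variety $X$. Let $X_1,\dots,X_r$ be the components of $X^T$. Derived restriction and decomposition into weights define a homomorphism
\[
\tau\colon G_0([X/G])\longrightarrow\bigoplus_{i=1}^r\ \bigoplus_{\lambda\in X^*(T)}K_{\mathrm{num}}(X_i).
\]

\begin{thm}\label{thm:fixed}
If $\sU\subseteq[X/G]$ is open with a proper good moduli space, then $\chi(\sU,-)$ factors through $\tau$. Consequently:
\begin{enumerate}
\item the moment measures on $[X/G]$ are exactly the functions $\varphi\circ\tau$ satisfying $\mathrm{(P)}$, $\mathrm{(N)}$ and $\mathrm{(A)}$, where $\varphi\colon\mathrm{im}(\tau)\to\mathbf{Z}$ is a homomorphism;
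\item whether $x$ lies in $\sU$ depends only on $\tau(\sO_{\overline{G.x}})$.
\end{enumerate}
\end{thm}
\begin{proof}
Let $H$ be a group acting on $X$. Call a class in $G_0^H(X)$ \emph{null} if it is a sum of classes
\[
\Phi_\kappa(\beta)=\mathrm{pr}_{X*}(\mathrm{pr}_S^*\beta\cdot\kappa),
\]
where $S$ is smooth projective with trivial action, $\kappa\in G_0^H(S\times X)$, and $\beta\in K_0(S)$ is numerically trivial.

Since $\sU$ has a proper good moduli space, $\kappa|_{S\times\sU}$ has a derived direct image $\kappa'\in K_0(S)$. The projection formula gives $\chi(\sU,\Phi_\kappa(\beta))=\chi(S,\beta\kappa')=0$. Likewise $\tau$ kills null classes. It remains to show that every $\alpha$ with $\tau(\alpha)=0$ is null.

\emph{First let $G=T$ and let $X$ be projective.} Choose a general cocharacter, with attracting cells $p_i\colon X_i^+\to X_i$. These are equivariantly locally trivial fibrations in representations of $T$. They can be numbered so that each $X_{\le i}=\bigcup_{j\le i}X_j^+$ is closed \cite{BB73,BB76}.

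Let $\Phi_i\colon K_0^T(X_i)\to G_0^T(X)$ be the transform whose kernel is the structure sheaf of the closure of the graph of $p_i$. Then $\Phi_i(\beta)$ comes from a class on $X_{\le i}$ that restricts to $p_i^*\beta$ on $X_i^+$. By the localization sequence and homotopy invariance \cite[Chapter 5]{CG}, we can write $\alpha=\sum_i\Phi_i(\beta_i)$.

The restriction of $\Phi_i(\beta)$ to $X_j$ vanishes for $j>i$. For $j=i$ it equals $\beta\cdot\sum_p(-1)^p[\Lambda^pN_i^\vee]$, where $N_i$ is the normal bundle of $X_i^+$ along $X_i$. The weights of the cocharacter on $N_i$ are non-zero and have the same sign. Looking at terms of extreme weight shows that multiplication by this sum is injective on $\bigoplus_\lambda K_{\mathrm{num}}(X_i)$.

Descending induction on $i$ now shows that all weight components of all $\beta_i$ are numerically trivial. So $\alpha$ is null.

\emph{Next let $G$ be arbitrary and $X$ projective.} Choose a Borel subgroup $B\supseteq T$. Restriction from $B$-equivariant to $T$-equivariant $G_0$ is bijective \cite[\S5.2]{CG}, both for $X$ and for $S\times X$. So $\alpha$ is null as a $B$-equivariant class. The map $\rho\colon[X/B]\to[X/G]$ is a bundle of flag varieties. Hence $\alpha=\rho_*\rho^*\alpha$, and $\rho_*$ preserves null classes.

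\emph{Finally let $X$ be proper.} The equivariant Chow lemma \cite{Sum} and equivariant resolution give an equivariant birational morphism $g\colon X'\to X$ with $X'$ smooth projective. Pullback preserves numerical triviality, so $g^*\alpha$ lies in the kernel of $\tau$ for $X'$. It is therefore null, and so is $\alpha=g_*g^*\alpha$.

Assertions (1) and (2) follow from the bijection and Lemma \ref{lem:cons}(1).
\end{proof}

\subsection{Finite stabilizers}

For a Deligne--Mumford stack, let $\mathrm{CH}_0$ be the rational Chow group of zero-cycles \cite{Vis}, and write $[x]$ for the class of $\B G_x$. The next result applies to the finite-stabilizer locus of any stack.

\begin{thm}\label{thm:DM}
The proper open substacks of a Deligne--Mumford stack $\sX$ correspond bijectively to the linear forms $\varphi\colon\mathrm{CH}_0(\sX)\to\mathbf{Q}$ such that
\[
\varphi([x])\in\{0,\,1/|G_x|\}\quad\text{for every point }x.
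\]
The substack attached to $\varphi$ is $\sU=\{x:\varphi([x])\ne0\}$.
\end{thm}
\begin{proof}
A proper open substack gives such a form by restricting cycles and taking the degree. A form is determined by its values on points. So it suffices to show that the set $\sU$ attached to $\varphi$ is open and proper.

For a path, the cycle of $\sY_c$ is $z_c=\sum_y\ell_y[y]$, where $\ell_y$ is the length of the \'etale local ring of $\sY_c$ at $y$. The orders of the stabilizers are bounded, so $\varphi$ maps integral cycles into a cyclic subgroup of $\mathbf{Q}$. The proofs of Lemmas \ref{lem:cons} and \ref{lem:open} now show that $\varphi(z_c)$ is constant and that $\sU$ is open.

Let $\gamma$ be a path in $\sU$, and form $\sY$ in $\sU\times C$. Let $n$ be the order of the stabilizer of a general point of $\gamma$. Fix $o\in C$ and put $R=\widehat\sO_{C,o}$. For $y\in\sY_o$, an \'etale chart at $y$ is quasi-finite and flat over $C$. Its local factor over $R$ is an \'etale affine morphism
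\[
[\Spec A_y/G_y]\to\sY_R,
\]
with $A_y$ finite and free of rank $\ell_y$ over $R$. The degree of this morphism on generic fibers is the positive integer $d_y=n\ell_y/|G_y|$.

Since $\varphi(z_o)=1/n$, we get $\sum_yd_y=1$. So there is exactly one $y$, and the morphism is birational and surjective. As in Step 3 of Proposition \ref{prop:limit}, it is an isomorphism. Thus $\sY_R$ is proper over $R$.

Every extension of $\gamma$ over $o$ factors through the closed substack $\sY$. Hence $\sU$ satisfies the valuative criteria for separatedness and properness.
\end{proof}

\begin{rmk}
Let $X$ be a smooth complex $G$-variety with generically finite stabilizers, and put $d=\dim X-\dim G$. As observed in \cite{HZ}, the degree on a proper open substack factors through $H_G^{2d}(X,\mathbf{Q})$. Theorem \ref{thm:DM} supplies the converse. A linear form on this finite-dimensional space defines a proper Deligne--Mumford open substack if it satisfies two conditions:
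\begin{itemize}
\item it kills the invariant subvarieties of dimension $\dim G$ with infinite stabilizers;
\item it takes the value $0$ or $1/|G_x|$ on $[\overline{G.x}]$ whenever $G_x$ is finite.
\end{itemize}
The first condition ensures that the form descends to $\mathrm{CH}_0$ of the finite-stabilizer locus. Choosing a basis among the orbit classes shows that there are at most $2^{\dim H_G^{2d}(X,\mathbf{Q})}$ such substacks.
\end{rmk}

\subsection{Failure of the Hilbert--Mumford criterion}

Exotic quotients by $\mathrm{SL}_2$ were studied by Bia\l{}ynicki-Birula and \'Swi\k{e}cicka \cite{BBSw}. The following example shows why our invariant has to involve the whole orbit closure.

\begin{prop}\label{prop:ex}
Let $G=\mathrm{PGL}_2$. There are a smooth projective $G$-fourfold $X$, an invariant open subset $U$ that is a $G$-torsor over $\mathbf{P}^1$, and a point $x\notin U$ with the following property: for every cocharacter of $G$, the attracting cell containing $x$ meets $U$.

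In particular, $U\ne\bigcap_{g\in G}gU'$ for every $T$-invariant open subset $U'$ with a proper good $T$-quotient.
\end{prop}
\begin{proof}
Write $2\times2$ matrices as pairs of columns, and put
\[
P=\{([v_1,v_2],\ell)\in\mathbf{P}^3\times\mathbf{P}^1:v_2\in\ell\}.
\]
This is the blow-up of $\mathbf{P}^3$ along a line. The group $G$ acts by left multiplication, with open orbit $G$. Consider the closed orbit $D=\{v_2=0,\ v_1\in\ell\}$.

No point of the open orbit tends to $D$ under a cocharacter. Indeed, write a non-trivial cocharacter as $\mathrm{diag}(1,t^a)$ with $a>0$, in a suitable basis. If the first coordinate of $v_2$ is non-zero, the limit has $v_2\neq0$. Otherwise $\ell$ is constantly the second axis, while the limit of $v_1$ spans the first axis.

In contrast, the arc $g(s)=[e_1,\,se_1+s^2e_2]$ tends to a point of $D$ as $s\to0$. So the equivariant birational morphism
\[
\sigma\colon\mathbf{A}^1\times G\to\mathbf{P}^1\times P,\qquad(s,h)\mapsto(s,h\,g(s)),
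\]
maps $\{0\}\times G$ onto $\{0\}\times D$.

Blow up the successive centers of the valuation $\mathrm{ord}_s$ until its center is a divisor \cite[Lemma 2.45]{KM}, and resolve singularities equivariantly. We obtain a smooth projective $G$-variety $X\to\mathbf{P}^1\times P$ that is an isomorphism outside $\{0\}\times D$.

The lift of $\sigma$ to $X$ is a local isomorphism at the generic point of $\{0\}\times G$. By equivariance it is a local isomorphism along this whole orbit, so it is an open immersion. Let $U$ be the union of its image with $(\mathbf{P}^1-\{0\})\times G$. This is a $G$-torsor over $\mathbf{P}^1$ and does not contain $x=(0,1)$.

For a cocharacter $\lambda$, let $p=\lim_{t\to0}\lambda(t)\in P$. Since $p\notin D$, the curve $\mathbf{P}^1\times\{p\}$ lifts to a connected $\lambda$-fixed curve in $X$. So the cell of $x$ contains $\mathbf{P}^1\times\{1\}$, which meets $U$.

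Finally, suppose that $U'\supseteq U$ has a proper good $T$-quotient. By \cite[Main Theorem]{Z1}, the complement of $U'$ is a union of attracting and repelling cells of $T$. Both cells through any point of $G.x$ meet $U$, so $G.x\subseteq U'$. Hence $x\in\bigcap_ggU'$.
\end{proof}

\end{document}
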